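\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmargin=2.7cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\lr[1]{\langle #1\rangle}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathscr{Q}}
\newcommand\A{\mathscr{A}}
\newcommand\U{\mathscr{U}}
\newcommand\Sc{\mathscr{S}}
\newcommand\g{\mathfrak{g}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\End{\operatorname{End}}
\newcommand\Tr{\operatorname{Tr}}

\begin{document}
\title{Polynomial integrals of convex billiards without continuous symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth convex plane billiard with a nontrivial first integral polynomial in the velocity is an ellipse. In higher dimension such integrals exist for ellipsoids and for tables invariant under a one-parameter group of rotations. We show that in every dimension $n\geq 16$ there are other examples. They have a finite symmetry group, depend on an arbitrary function, and carry $2n-O(\log^3 n)$ independent polynomial integrals. They are attached to linear systems of quadrics. For any such system we determine all polynomial integrals of the general table, and we show that $16$ is the least dimension in which this construction gives something new.
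\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$ be a \emph{table}, that is, a convex body whose boundary $\Gamma$ is smooth with positive curvature. A \emph{polynomial integral} of $\Omega$ is a function $F(x,p)$ of the position and the velocity, polynomial in $p$, which is constant along billiard trajectories. It is \emph{trivial} if it is a polynomial in $H:=|p|^2$.

There are two classical sources of nontrivial integrals. An ellipsoid has quadratic ones, and a table invariant under a one-parameter group of rotations has a linear one. For $n=2$ there is no other table with a nontrivial integral: this is the polynomial Birkhoff conjecture, now a theorem. We prove that the corresponding statement in higher dimension is false, and by a wide margin. Write $n=\sum_a d_a16^a$ in base $16$, and put
\[b(n):=\sum_a d_a(4a+1)(8a+3)\,,\qquad\mbox{so that }\ b(n)=O(\log^3n)\,.\]

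\begin{theo}
For every $n\geq 16$ there are tables $\Omega\subset \R^n$ with real analytic boundary, arbitrarily close to a ball, with the following properties.

\emph{a)} $\Omega$ is not an ellipsoid and its group of isometries is finite, but it has a nontrivial integral which is quadratic in $p$.

\emph{b)} $\Omega$ has at least $2n-b(n)$ functionally independent polynomial integrals. They restrict to functionally independent first integrals of the geodesic flow of $\Gamma$.

\emph{c)} The number of \emph{distinct} Dirichlet eigenvalues of $\Omega$ in $[0,\lambda]$ is $O(\lambda^{b(n)})$.
\end{theo}

Parts b) and c) are meant for large $n$. For instance b) gives $341$ independent integrals when $n=256$, which is more than the number of degrees of freedom. It gives $7841$ when $n=4096$, in a phase space of dimension $8192$.

\subsection{Comments}
1) The plane case was proved by Glutsyuk \cite{Gl}, completing work of Bolotin \cite{Bol} and of Bialy and Mironov \cite{B-M1}; see the survey \cite{B-M2}. For the integrals of the ellipsoid see \cite{M-V}. In dimension $\geq 3$, Berger \cite{Be} and Gruber \cite{Gr} characterized ellipsoids by the existence of a single caustic, which points to more rigidity than in the plane. I know of no earlier example of a table with a nontrivial polynomial integral outside the two classical families.

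\smallskip
2) The algebraic ingredients are known. Clifford systems were used by Ferus, Karcher and M\"unzner \cite{F-K-M} to build inhomogeneous isoparametric hypersurfaces, and by Radeschi \cite{R} to build singular Riemannian foliations which do not come from a group action. Mendes and Radeschi \cite{M-R} related such foliations to Jordan algebras; the polynomials attached to a representation of a Jordan algebra were studied by Clerc \cite{C}. It is also known that a Riemannian submersion with totally geodesic fibers, such as the Hopf map $S^{15}\rightarrow S^8$, gives a Killing tensor \cite{H-M-S} and an operator commuting with the Laplacian \cite{BB-B}. What is new here is the application to billiards, the count of the integrals, and their complete determination for the general table (Theorem \ref{general}).

\smallskip
3) The bound $n\geq 16$ is optimal for our construction (Proposition \ref{sixteen}). We do not classify all tables with a polynomial integral, and we prove nothing about arbitrary tables of dimension $\leq 15$. We do not claim that the integrals in b) Poisson commute, so the Theorem does not bear on the characterization of \emph{completely} integrable tables.

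\subsection{Strategy}
We begin with an explicit quartic table in $\R^{16}$, for which a) can be checked by hand (\S\,\ref{16}). In general we start from a linear system $\Q$ of quadratic forms, and consider the tables whose equation is a function of these forms. Free motion and reflection then preserve the orbits of one linear algebraic group acting on the phase space, so the invariants of this group are integrals (\S\,\ref{tables}). For the general table these invariants and $H$ generate all polynomial integrals, which allows us to control the isometries (\S\,\ref{gen}). Parts a) and b) follow by choosing $\Q$ so that the group is small and no infinitesimal rotation commutes with $\Q$ (\S\,\ref{proof}). The bound $16$ is discussed in \S\,\ref{bound}, and c) is proved in \S\,\ref{spec}.

\subsection{Notations}
We put $V=\R^n$, with its scalar product $\lr{\ ,\ }$ and its unit sphere $S$. We identify $T^*V$ with $V\times V$, with coordinates $(x,p)$ and the usual Poisson bracket. The space of symmetric endomorphisms of $V$ is $\Sym(V)$, and $q_A(x):=\lr{Ax,x}$ for $A\in\Sym(V)$. For $\nu\neq 0$, $\sigma_\nu$ is the reflection in $\nu^{\perp}$.

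A Killing tensor on a connected open subset of $V$ has polynomial coefficients. Thus a polynomial integral of $\Omega$ is the same as an element $F$ of $\R[x,p]$ such that
\[\{H,F\}=0\,,\qquad F(x,\sigma_\nu p)=F(x,p)\quad\mbox{for $x\in\Gamma$ and $\nu$ normal to $\Gamma$ at $x$.}\]

A \emph{Clifford system} on $V$ is a family $P_1,\ldots,P_k$ in $\Sym(V)$ with $P_iP_j+P_jP_i=2\delta_{ij}$. For $k=8a$ there is a Clifford system on $\R^{16^a}$ whose ordered products $P_I$, $I\subset\{1,\ldots,k\}$, form a basis of $\End(\R^{16^a})$ \cite[I, \S\,4--5]{L-M}.

\section{The case $n=16$}\label{16}
Let $P_1,\ldots,P_8$ be a Clifford system on $V=\R^{16}$ as above; put $P_0=1$ and $q_i=q_{P_i}$. For $I\neq\varnothing$, $P_I$ anticommutes with some $P_j$, so $\Tr P_I=0$. Choose small real numbers $a_1,\ldots,a_8$, linearly independent over $\mathbb{Q}$. Then
\[\Omega:=\Bigl\{x\in V\ \Big|\ |x|^4+\sum_{i=1}^8a_i\,q_i(x)^2\leq 1\Bigr\}\]
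is a table, since its boundary is $C^2$-close to $S$.

\begin{prop}\label{casimir}
The polynomial
\[F:=\sum_{i=0}^8\bigl(q_i(x)q_i(p)-\lr{P_ix,p}^2\bigr)+\sum_{1\leq i<j\leq 8}\lr{P_iP_jx,p}^2\]
is a nontrivial integral of $\Omega$.
\end{prop}
\pr Put $D_i=q_i(x)q_i(p)-\lr{P_ix,p}^2$, and $M_{ij}=\lr{P_iP_jx,p}$ for distinct $i,j\geq 1$. The first is a Gram determinant and the second is an alternating form in $(x,p)$. Both are unchanged by $x\mapsto x+tp$, so $\{H,F\}=0$. For the same reason they are unchanged by $p\mapsto p+tx$.

Fix $l\geq 1$, and let $\partial$ be the derivative with respect to $p$ in the direction $P_lx$. We have
\begin{align*}
\tfrac12\,\partial D_0&=|x|^2\lr{P_lx,p}-q_l(x)\lr{x,p}\,,\\
\tfrac12\,\partial D_l&=q_l(x)\lr{x,p}-|x|^2\lr{P_lx,p}\,,\\
\tfrac12\,\partial D_i&=q_i(x)M_{il}\qquad (i\neq 0,l)\,.
\end{align*}
Next, $\partial M_{ij}=\lr{P_lP_iP_jx,x}$. This is zero if $l\notin\{i,j\}$, because $P_lP_iP_j$ is then skew-symmetric, while $\partial M_{il}=-q_i(x)$. Adding up, we get $\partial F=0$.

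Therefore $F(x,p)$ does not change when we add to $p$ a linear combination of $x,P_1x,\ldots,P_8x$. The normal vector $|x|^2x+\sum a_iq_i(x)P_ix$ is such a combination, so $F$ is invariant under reflection. Finally the trace of the quadratic form $F(x,\cdot)$ is $(15-8+28)|x|^2$. It depends on $x$, so $F$ is not a polynomial in $H$.\qed

\begin{rem}\label{anyk}
The computation applies to any Clifford system with $k\geq 2$ elements on $\R^m$. The trace is then $\bigl(m-1-k+\binom k2\bigr)|x|^2$, which is nonzero for $k\geq 8$.
\end{rem}

\begin{prop}
The table $\Omega$ has at most $2^9$ isometries. In particular it is not an ellipsoid.
\end{prop}
\pr An isometry $g$ of $\Omega$ fixes the center of symmetry $0$, hence preserves the quartic $f=\sum a_iq_i^2$. Define an endomorphism $T$ of $\Sym(V)$ by $q_{T(A)}=\sum_{r,s} A_{rs}\,\partial^2f/\partial x_r\partial x_s$. It commutes with conjugation by $g$, and
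\[T(A)=\sum_i a_i\bigl(4\Tr(AP_i)P_i+8P_iAP_i\bigr)\,.\]
Those $P_I$ which are symmetric form a basis of $\Sym(V)$, in which $T$ is diagonal. The eigenvalue of $P_j$ is $72a_j-8\sum_{i\neq j}a_i$; for $|I|\neq 1$ that of $P_I$ has the form $8\sum\pm a_i$. By our choice of the $a_i$, the eigenvalue of $P_j$ is simple, so $gP_jg^{-1}=\pm P_j$. Since the $P_j$ generate $\End(V)$, these eight signs determine $g$ up to $\pm1$. On the other hand, an ellipsoid in $\R^{16}$ has at least $2^{16}$ isometries.\qed

\section{Tables defined by a system of quadrics}\label{tables}
From now on $\Q$ is a subspace of $\Sym(V)$ of dimension $\geq 2$ which contains the identity. Let $q:V\rightarrow\Q^*$ be the quadratic map given by $q(x)(A)=q_A(x)$. For $x\in V$ we put $\Q x=\{Ax\ |\ A\in\Q\}$.

Let $\U$ be the set of $\varphi\in C^\infty(\Q^*)$ such that $\varphi\circ q>0$ on $S$ and the hypersurface
\[\Gamma_\varphi:=\{\varphi(q(u))\,u\ |\ u\in S\}\]
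bounds a table $\Omega_\varphi$. We call these the \emph{$\Q$-tables}. The set $\U$ is open in the Fr\'echet space $C^\infty(\Q^*)$ and contains the positive constants. Polynomials are dense in $\U$, and give tables with analytic boundary.

Let $u\in S$, $r=\varphi(q(u))$ and $B=d\varphi(q(u))\in\Q$. The gradient of $\varphi\circ q$ on $S$ at $u$ is $2(Bu-q_B(u)u)$. Hence the normal line to $\Gamma_\varphi$ at $ru$ is spanned by $Au$, where
\begin{equation}\label{normal}
A=(r+2q_B(u))\cdot 1-2B\ \in\Q\,.
\end{equation}

Let $\g$ be the Lie algebra of quadratic polynomials on $T^*V$ generated, under the Poisson bracket, by $H$ and the functions $q_A(x)$, $A\in\Q$. We put
\[\A:=\{F\in\R[x,p]\ |\ \{\g,F\}=0\}\,.\]
Thus $F$ lies in $\A$ if and only if it is invariant under the transformations
\begin{equation}\label{shears}
(x,p)\mapsto(x+tp,p)\quad(t\in\R)\,,\qquad (x,p)\mapsto (x,p+Ax)\quad (A\in\Q)\,.
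\end{equation}
Taking $A$ scalar, we see that $\A$ is fixed by the group $\operatorname{SL}_2(\R)$ acting by $(x,p)\mapsto(ax+bp,cx+dp)$.

\begin{prop}\label{integrals}
$1)$ The transcendence degree $N$ of $\A$ is at least $2n-\dim\g$.

$2)$ Every element of $\A$ is an integral of every $\Q$-table $\Omega_\varphi$, and restricts to a first integral of the geodesic flow of $\Gamma_\varphi$.

$3)$ Let $F_1,\ldots,F_N\in\A$ be algebraically independent. If $\Gamma_\varphi$ is analytic, their restrictions to $T\Gamma_\varphi$ have independent differentials on a dense open set.
\end{prop}
\pr 1) Let $G\subset\operatorname{Sp}_{2n}(\C)$ be the group generated by the transformations (\ref{shears}) with complex parameters. It is generated by connected unipotent subgroups. So it is a connected algebraic group with Lie algebra $\g_\C$ \cite[2.2 and 7.6]{Bor}, and it has no nontrivial character. By Rosenlicht's theorem \cite[\S\,2.3]{P-V}, the transcendence degree of $\C(x,p)^G$ is the codimension of a general orbit, which is $\geq 2n-\dim\g$. If an invariant rational function is written as a quotient of coprime polynomials, these are semi-invariant, hence invariant. Thus $\C(x,p)^G$ is the fraction field of $\C[x,p]^G=\A\otimes\C$.

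2) By (\ref{normal}) the normal line at $x\in\Gamma_\varphi$ lies in $\Q x$. So for $F\in\A$ the function $F(x,\cdot)$ is constant in the normal direction, and in particular invariant under the reflection. Along a geodesic, $\dot x=p$ and $\dot p$ is normal, so both terms of $\frac{d}{dt}F=\lr{\partial_xF,p}+\lr{\partial_pF,\dot p}$ vanish.

3) Let $x\neq 0$ and $p\in V$. Choose $t>0$ with $tx\in\Gamma_\varphi$. Since $x$ is transversal to $\Gamma_\varphi$ at $tx$, there is $c\in\R$ such that $t^{-1}p+cx$ is tangent there. Thus the $\operatorname{SL}_2(\R)$-orbit of $(x,p)$ meets $T\Gamma_\varphi$. Therefore the image of $T\Gamma_\varphi$ by $(F_1,\ldots,F_N)$ contains the image of $\{x\neq 0\}$, which has nonempty interior in $\R^N$. By Sard's theorem the restricted map has rank $N$ somewhere, hence on a dense open set by analyticity.\qed

\section{Integrals of the general table}\label{gen}
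\subsection{Results}
Let $K_d$ be the space of polynomials $F$ of degree $\leq d$ in $p$ with $\{H,F\}=0$, and let $I_d(\varphi)\subset K_d$ be the subspace of integrals of $\Omega_\varphi$. By Proposition \ref{integrals} it contains $K_d\cap\A[H]$.

\begin{thm}\label{general}
For each $d$, the set $\U_d$ of $\varphi\in\U$ such that $I_d(\varphi)=K_d\cap \A[H]$ is open and dense in $\U$. Hence, for $\varphi$ in a residual subset of $\U$, the algebra of all polynomial integrals of $\Omega_\varphi$ is $\A[H]$.
\end{thm}

\begin{cor}\label{finite}
Assume that no nonzero skew-symmetric endomorphism of $V$ commutes with $\Q$. Then for $\varphi$ in a dense open subset of $\U$, the table $\Omega_\varphi$ has a finite group of isometries and is not an ellipsoid.
\end{cor}
\pr The table is symmetric about $0$, so its isometries form a closed subgroup of $\operatorname{O}(V)$. An element $L$ of the Lie algebra of this group gives the integral $\lr{Lx,p}$. Suppose $\varphi\in\U_1$. Then this integral lies in $\A[H]$. It is invariant under $(x,p)\mapsto(t^{-1}x,tp)$, which fixes $\A$ and multiplies $H$ by $t^2$, so it lies in $\A$. By (\ref{shears}) we get $\lr{Lx,Ax}=0$ for all $x\in V$ and $A\in\Q$, that is, $AL=LA$. Hence $L=0$, and the group is finite.

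The table $\Omega_\varphi$ is an ellipsoid if and only if $(\varphi\circ q)^{-2}$ agrees on $S$ with a quadratic form. This is a closed condition. Since $q$ is not constant on $S$, an arbitrarily small perturbation of $\varphi$ can change $\varphi\circ q$ on $S$ while leaving it unchanged on a nonempty open subset of $S$. So the condition holds on no open subset of $\U$.\qed

\subsection{The integrals common to all $\Q$-tables}
We will use the derivations
\[e=\sum x_i\frac{\partial}{\partial p_i}\ ,\qquad f=\sum p_i\frac{\partial}{\partial x_i}\ ,\qquad [e,f]=\sum x_i\frac{\partial}{\partial x_i}-\sum p_i\frac{\partial}{\partial p_i}\ ,\]
which span a copy of $\mathfrak{sl}_2$. The equation $\{H,F\}=0$ reads $fF=0$. In a finite-dimensional representation of $\mathfrak{sl}_2$ the kernel of $f$ has nonpositive weights. So the elements of $K_d$ have degree $\leq d$ in $x$, and $K_d$ is finite-dimensional.

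\begin{lem}\label{common}
Let $F\in\R[x,p]$ satisfy $fF=0$, and $F(x,\sigma_\nu p)=F(x,p)$ for all $x,p$ and all nonzero $\nu\in\Q x$. Then $F\in\A[H]$.
\end{lem}
\pr The hypotheses pass to the bihomogeneous components of $F$, so we may assume that $F$ is nonzero, of degree $\alpha$ in $x$ and $\beta$ in $p$. Let $U\subset V$ be the dense open cone where $\dim\Q x$ is maximal. This dimension is $\geq 2$, because $\Q$ contains the identity and a non-scalar element.

For $x\in U$ the polynomial $F(x,\cdot)$ is invariant under the orthogonal group of $\Q x$. Write $p=p'+p''$ with $p'\in\Q x$ and $p''\perp\Q x$. Then $F(x,\cdot)$ is a polynomial in $p''$ and $|p'|^2=H-|p''|^2$. Hence we have on $U\times V$ a unique expansion
\[F=\sum_jH^jF_j\,,\]
where $F_j(x,p)$ is a polynomial in $p''$ which depends smoothly on $x$. It is homogeneous of degree $\alpha$ in $x$ and $\beta-2j$ in $p$. Since $x\in\Q x$ we have $eF_j=0$, hence $efF_j=(\alpha-\beta+2j)F_j$. Using $fH=0$ and $eH=2\lr{x,p}$, we get
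\[0=efF=2\lr{x,p}\sum_jjH^{j-1}fF_j+\sum_j(\alpha-\beta+2j)H^jF_j\,.\]
Fix $x$ and $p''$, and let $p'$ vary in the nonzero space $\Q x\cap x^\perp$. Then $\lr{x,p}=0$, the $F_j$ are constant, and $H$ takes infinitely many values. Therefore $(\alpha-\beta+2j)F_j=0$ for all $j$, so that $F=H^jF_j$ for a single $j$.

Divide $F$ by $H^j$, which is monic in $p_1$. The remainder is a polynomial which vanishes on $U\times V$, so $F_j$ is a polynomial in $(x,p)$. It is killed by $f$, and invariant under $p\mapsto p+Ax$ for $A\in \Q$. Thus $F_j\in\A$.\qed

\subsection{Proof of Theorem \ref{general}}
For $u\in S$, invariance under the reflection at the point $\varphi(q(u))u$ is a system of linear equations on $K_d$. By (\ref{normal}) this system depends only on $u$ and on the $1$-jet of $\varphi$ at $q(u)$, and it does so continuously. For a given $\varphi$, the equations at finitely many points $u_1,\ldots,u_m$ suffice to define $I_d(\varphi)$. Hence $\dim I_d$ is upper semicontinuous, and $\U_d$ is open.

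Let $\mathscr{W}\subset\U$ be a nonempty open set. Choose $\varphi\in\mathscr{W}$ with $\dim I_d(\varphi)$ minimal, and $u_1,\ldots,u_m$ as above. We will show that $\varphi\in\U_d$. The set $q(S)$ is connected and is not a point, so there is $u_0\in S$ with $q(u_0)\neq q(u_i)$ for $1\leq i\leq m$. Let $\chi\in C^\infty(\Q^*)$ be equal to $1$ near $q(u_0)$ and to $0$ near the other $q(u_i)$. For a small affine function $\ell$ on $\Q^*$ we have $\varphi+\chi\ell\in\mathscr{W}$, and $I_d(\varphi+\chi\ell)\subset I_d(\varphi)$ since the equations at $u_1,\ldots,u_m$ have not changed. By minimality this inclusion is an equality.

Let $F\in I_d(\varphi)$. Let $u$ vary near $u_0$ and $\ell$ near $0$, and let $(r,B)$ be the $1$-jet of $\varphi+\chi\ell$ at $q(u)$. The triples $(u,r,B)$ fill an open subset of $S\times\R_{>0}\times\Q$. With $A$ given by (\ref{normal}), we have $F(x,\sigma_{Ax}p)=F(x,p)$ for $x=ru$, and this still holds if $A$ is multiplied by $t\neq 0$.

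Now the map $(u,r,B,t)\mapsto(ru,tA)$ is a submersion to $V\times\Q$. Indeed, as $B$ varies, $A$ describes the affine hyperplane $\{q_A(u)=r\}$ of $\Q$, which does not contain $0$. Therefore the expression
\[|Ax|^{2d}\bigl(F(x,\sigma_{Ax}p)-F(x,p)\bigr)\,,\]
which is a polynomial in $(x,A,p)$, vanishes on an open set, hence identically. By Lemma \ref{common} we have $F\in\A[H]$. Thus $\U_d$ is dense. The last assertion follows by intersecting the $\U_d$.\qed

\section{Proof of parts a) and b) of the Theorem}\label{proof}
Write $V$ as an orthogonal sum of blocks, with $d_a$ blocks of dimension $16^a$ for each $a\geq 0$. On a block $W$ of dimension $16^a$ choose a Clifford system $P_1,\ldots,P_k$, with $k=8a$, which generates $\End(W)$. Let $\Q_W$ be the span of $1_W,P_1,\ldots,P_k$. We take for $\Q$ the direct sum of the $\Q_W$, viewed as a space of block diagonal endomorphisms.

\begin{lem}\label{dim}
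We have $\dim\g\leq b(n)$.
\end{lem}
\pr For a block $W$, let $\mathfrak{l}_W\subset\End(W)$ be the span of $1_W$, the $P_i$ and the $P_iP_j$. The Clifford relations show that $\mathfrak{l}_W$ is a Lie algebra stable under transposition. They also show that for $A,B\in\Q_W$ and $L\in\mathfrak{l}_W$,
\[BA\in\mathfrak{l}_W\,,\qquad AL+{}^tLA\in\Q_W\,.\]
Let $\g_W$ be the span of the functions $q_A(x)$, $q_B(p)$ and $\lr{Lx,p}$, with $A,B\in\Q_W$ and $L\in\mathfrak{l}_W$. Up to constant factors, the nonzero brackets of such functions are
\[\lr{BAx,p}\,,\quad q_{AL+{}^tLA}(x)\,,\quad q_{LB+B\,{}^tL}(p)\,,\quad\lr{[L,L']x,p}\,.\]
So $\g_W$ is a Lie algebra, of dimension $3(k+1)+\binom k2=(4a+1)(8a+3)$. The sum of the $\g_W$ is a Lie algebra of dimension $b(n)$ which contains the generators of $\g$.\qed

\medskip
An endomorphism of $V$ which commutes with $\Q$ preserves each block $W$ and commutes with $\End(W)$. So it is scalar on each block, and it is zero if it is skew-symmetric. By Corollary \ref{finite} we can choose a polynomial $\varphi$, as close as we like to the constant $1$, such that $\Omega_\varphi$ has a finite group of isometries and is not an ellipsoid.

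Since $n\geq 16$, some block $W$ has $k\geq 8$. Form the polynomial $F$ of Proposition \ref{casimir} and Remark \ref{anyk} with the components of $x$ and $p$ in $W$. It is invariant under the transformations (\ref{shears}), quadratic in $p$, and not a polynomial in $H$. By Proposition \ref{integrals}, 2) this proves a). Part b) follows from Proposition \ref{integrals} and Lemma \ref{dim}, since algebraically independent polynomials have independent differentials on a dense open subset of $T^*V$.\qed

\begin{rem}
One may instead take $\lfloor n/16\rfloor$ blocks of dimension $16$, and the others of dimension $1$. This gives tables as in a) with $\lfloor n/16\rfloor$ independent nontrivial quadratic integrals \emph{in involution}, one for each block of dimension $16$.
\end{rem}

\section{The bound $n\geq 16$}\label{bound}
We return to an arbitrary system $\Q$.

\begin{prop}\label{sixteen}
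Assume $n\leq 15$. Then either all $\Q$-tables are invariant under a common one-parameter group of rotations, or the general $\Q$-table has only trivial polynomial integrals.
\end{prop}
\pr A nonzero skew-symmetric endomorphism commuting with $\Q$ generates a group of rotations which preserves $q$, hence every $\Q$-table. Assume that there is no such end morphism. By Theorem \ref{general} we have to prove $\A=\R$.

Let $J\subset\Sym(V)$ be the Jordan algebra generated by $\Q$, for the product $A\circ B=\frac12(AB+BA)$. Since $\{q_A,\{q_B,H\}\}=8q_{A\circ B}$, the Lie algebra $\g$ contains $q_A(x)$ for all $A\in J$. We use the classification of Euclidean Jordan algebras and of their representations (see \cite{C}, \cite{M-R}). It gives an orthogonal decomposition $V=\bigoplus V_s$ with $J=\bigoplus J_s$, where each pair $(J_s,V_s)$ is of one of the following types:

$\bullet$ $J_s$ is the algebra of Hermitian $r\times r$ matrices over $\mathbb{K}=\R$, $\C$ or $\mathbb{H}$, acting diagonally on $V_s=(\mathbb{K}^r)^m$;

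$\bullet$ $J_s$ is spanned by the identity and a Clifford system on $V_s$ with $k\geq 3$ elements.

In the second case $k\leq 7$, because a Clifford system with $k\geq 8$ requires dimension $\geq 16$. For $3\leq k\leq 7$ the commutant of an irreducible Clifford module is $\C$ or $\mathbb{H}$ \cite[I, \S\,4]{L-M}. This commutant is stable under transposition and its symmetric elements are scalar, so it contains a nonzero skew-symmetric element. Extending it by zero, we contradict our assumption.

In the first case our assumption forces $\mathbb{K}=\R$ and $m=1$. Thus $J=\bigoplus\Sym(V_s)$, and $Jx=V$ for general $x$. An element $F$ of $\A$ is therefore independent of $p$, and $\{H,F\}=0$ shows that it is constant.\qed

\section{The Dirichlet spectrum}\label{spec}
In view of Lemma \ref{dim}, part c) of the Theorem is a special case of the next result.

\begin{prop}
For any $\Q$-table $\Omega$, the number of distinct Dirichlet eigenvalues in $[0,\lambda]$ is $O(\lambda^{\dim\g})$.
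\end{prop}
\pr Let $\Sc=\C[x]\,e^{-|x|^2/2}\subset L^2(V)$. It is the direct sum of the eigenspaces $\Sc_d$ of the operator $D=-\Delta+|x|^2$, with eigenvalues $2d+n$, $d\geq 0$. Weyl quantization defines a representation of $\g_\C$ on $\Sc$. Its image is stable under adjunction, and contains $\Delta$, $D$ and the multiplications by $q_A$, $A\in\Q$. We have $\g_\C=\mathfrak{p}^-\oplus\mathfrak{k}\oplus\mathfrak{p}^+$, where the three summands shift $d$ by $-2$, $0$ and $2$. Here $\mathfrak{k}$ is the Lie algebra of the centralizer of $D$ in $G$, a reductive subgroup of $\operatorname{GL}_n(\C)$. It acts on $\Sc_d$ as on the $d$-th symmetric power of $\C^n$, twisted by a fixed character.

Submodules of $\Sc$ are graded and have invariant orthogonal complements. Hence we have an orthogonal decomposition
\[\Sc=\bigoplus_\tau M_\tau\otimes E_\tau\,,\]
where the $M_\tau$ are pairwise non-isomorphic simple $\g_\C$-modules and the multiplicity spaces $E_\tau$ are finite-dimensional. By the Poincar\'e--Birkhoff--Witt theorem, the lowest graded piece $M_\tau^0$ of $M_\tau$ is a simple $\mathfrak{k}$-module, which generates $M_\tau$ under $\mathfrak{p}^+$ and determines it up to isomorphism.

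Let $r$ be the rank of $\mathfrak{k}$ and $s$ its number of positive roots. The highest weights of $\mathfrak{k}$ in $\Sc_{\leq L}$ lie in a translated lattice of rank $r$ and have norm $O(L)$. So there are $O(L^r)$ of them, and by Weyl's dimension formula each corresponding simple module has dimension $O(L^s)$. It follows that
\begin{equation}\label{length}
\sum_\tau\dim(M_\tau)_{\leq L}=O(L^{r+s+\dim\mathfrak{p}^+})=O(L^{\dim\g})\,.
\end{equation}
The left hand side is the length of $\Sc_{\leq L}$ as a representation of the group $\mathscr{G}:=\prod_\tau \operatorname{U}(E_\tau)$.

The action of $\mathscr{G}$ extends unitarily to $L^2(V)$. The operators $\Delta$ and $q_A$ are essentially self-adjoint on $\Sc$, which consists of analytic vectors for them, so $\mathscr{G}$ commutes with their spectral projections. In particular it preserves $H^1(V)$ and the form $\|\nabla u\|^2$. It also commutes with multiplication by the characteristic function of $\Omega$, which is a Borel function of the $q_A$. Since $\Gamma$ is smooth, $H^1_0(\Omega)$ is the space of elements of $H^1(V)$ which vanish outside $\Omega$. Therefore $\mathscr{G}$ preserves each Dirichlet eigenspace.

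Let $Y_\lambda$ be the sum of the eigenspaces with eigenvalue $\leq\lambda$, and let $R=\max_\Omega|x|$. For $u\in Y_\lambda$ the quadratic form of $D$ satisfies
\[\|\nabla u\|^2+\|\,|x|u\|^2\leq(\lambda+R^2)\|u\|^2\,.\]
So the orthogonal projection $Y_\lambda\rightarrow\Sc_{\leq L}$ is injective as soon as $2L\geq\lambda+R^2$. It is also $\mathscr{G}$-equivariant. The number of distinct eigenvalues $\leq \lambda$ is at most the length of the $\mathscr{G}$-module $Y_\lambda$, and we conclude by (\ref{length}).\qed

\medskip
By Weyl's law, the number of eigenvalues $\leq\lambda$ counted with multiplicity is of order $\lambda^{n/2}$. So for $n$ large the tables of the Theorem have eigenvalues $\leq\lambda$ of multiplicity at least a constant times $\lambda^{n/2-b(n)}$, although their group of isometries is finite.

\end{document}
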